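\documentclass[10pt]{amsart}
\usepackage{latexsym,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\Kob}{{\mathcal K}}
\newcommand{\Kout}{\Rn\backslash\Kob}
\newcommand{\Lb}{\underline{L}}
\newcommand{\ang}{\nabla\mkern-13mu/\,}
\newcommand{\En}{{\mathcal E}}

\title[The Strauss problem with large data]
{Concerning the Strauss problem with large data: scattering of global solutions to subconformal Dirichlet-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we describe the global solutions of the equations in the Strauss conjecture when the data are not small. Our main result is that, for every power between the short range threshold and the conformal power, a solution with compactly supported data that exists for all time is asymptotic to a free wave. No smallness, symmetry or a priori bound is assumed. The result holds in all dimensions $n\ge3$, both in Minkowski space and outside of star-shaped obstacles. The convergence is in norms that fall short of the energy norm by an arbitrarily small amount of regularity, and for the nonlinearity $|u|^p$ we must in general omit a sparse set of times.

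The Strauss conjecture \cite{Strauss} says that $\square u=|u|^p$ and $\square u=|u|^{p-1}u$ have global solutions for small data when $p>p_c$, where $p_c>1$ solves $(n-1)p_c^2-(n+1)p_c-2=0$. In Minkowski space this goes back to John \cite{John} for $n=3$ and Zhou \cite{Zhou} for $n=4$, and higher dimensions were treated by Georgiev, Lindblad and Sogge \cite{GLS} and Tataru \cite{Ta}. For $|u|^p$ the condition $p>p_c$ is necessary \cite{John}, \cite{Si}, \cite{YZ}. Du, Metcalfe, Sogge and Zhou \cite{DMSZ} proved the obstacle version for $n=4$, and Hidano, Metcalfe, Smith, Sogge and Zhou \cite{HMSSZ} did so for $n=3,4$. In all of these works the solution is a perturbation of a linear one. Large solutions can blow up \cite{Le}, and the small data theory gives no information on those that do not.

Scattering for large data has mostly been studied for the defocusing equation, whose energy is coercive; see Ginibre and Velo \cite{GV} and Yang \cite{Y}. For the focusing sign, radial solutions in three dimensions with $3\le p<5$ scatter if their critical Sobolev norm is assumed to stay bounded \cite{DL}, \cite{Sh}. For the energy-critical power, Duyckaerts, Kenig and Merle classified all radial global solutions in three dimensions \cite{DKM13}, and they found the radiation term of bounded nonradial ones \cite{DKM19}. The cubic equation in three dimensions has global solutions that behave like $\sqrt2/t$ inside the light cone \cite{BZ}, \cite{DZ}, \cite{DN}. Duyckaerts and Negro \cite{DN} conjectured that all of its global solutions have bounded energy norm and are asymptotically linear outside of light cones. We know of no earlier description of all the global nonradial solutions for either of the two nonlinearities below the conformal power.

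We turn to the statements. Let $n\ge3$, and consider
\begin{equation}\label{eq}
\begin{cases}
\square u=F(u),\quad (t,x)\in\R_+\times\Kout
\\
u(t,x)=0,\quad x\in\partial\Kob
\\
u(0,x)=f(x),\quad \partial_tu(0,x)=g(x),
\end{cases}
\end{equation}
where $\square=\partial_t^2-\Delta$, $F(u)$ is $|u|^{p-1}u$ or $|u|^p$, and
\begin{equation}\label{range}
1+\frac2{n-1}<p<1+\frac4{n-1}.
\end{equation}
This interval contains $p_c$. The obstacle $\Kob\subset\{|x|<R\}$ is either empty, or it is compact, smooth and star-shaped, so that $x\cdot\nu\ge0$ on $\partial\Kob$ with $\nu$ the outer normal of $\Kob$. The data $(f,g)\in H^1_0\times L^2$ are real and vanish for $|x|>R$.

By a \emph{global solution} we mean a solution
$$u\in C(\R_+;H^1_0)\cap C^1(\R_+;L^2),\qquad F(u)\in L^1_{\rm loc}(\R_+;L^2),$$
that vanishes for $|x|>t+R$. The condition on $F(u)$ is automatic when $n=3$. In any dimension it holds for solutions that are locally bounded in $H^2$, and so for classical solutions and for those in \cite{DMSZ}. We extend $u$ by zero to $\Kob$ and write $u'=(\partial_tu,\nabla_xu)$. A \emph{free wave} is a solution of $\square v=0$ in $\R\times\Rn$ with data in $\dot H^1\times L^2$.

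Our first result is for the focusing power.

\begin{theorem}\label{thm1}
Let $F(u)=|u|^{p-1}u$ with $p$ as in \eqref{range}, and let $u$ be any global solution of \eqref{eq}. Then
\begin{equation}\label{Lp}
\int_0^\infty\!\!\int|u|^{p+1}\,dx\,dt\le C\bigl(\|\nabla f\|_2^2+\|g\|_2^2\bigr),
\end{equation}
where $C$ depends only on $n$, $p$ and $R$. The norms $\|u'(t)\|_2$ are bounded in terms of $n$, $p$, $R$ and $\|\nabla f\|_2+\|g\|_2$, and $\|u(t)\|_{p+1}\to0$ as $t\to\infty$. Moreover, there is a free wave $v$ so that
\begin{equation}\label{scat}
\lim_{t\to\infty}\|u'(t)-v'(t)\|_{H^{-\delta}(\Rn)}=0\quad\text{for every }\,\delta>0.
\end{equation}
\end{theorem}

Thus a solution either fails to exist globally or it scatters. Note that \eqref{scat} gives convergence in the energy norm on every bounded range of frequencies. As in the theorem of Tsutsumi and Yajima \cite{TY} for the defocusing Schr\"odinger equation, the convergence is in a weaker norm than the one in which the solution is bounded. We do not know whether one can take $\delta=0$, except for radial solutions (see \S 6).

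Our other result is for the nonlinearity of John and Strauss, whose potential energy has no sign. Set
\begin{equation}\label{exps}
c=\frac{n-1}2,\qquad m=c(p-1),\qquad \kappa=2-m,
\end{equation}
so that \eqref{range} says that $1<m<2$, or equivalently that $0<\kappa<1$.

\begin{theorem}\label{thm2}
Let $F(u)=|u|^p$ with $p$ as in \eqref{range}, and let $u$ be any global solution of \eqref{eq}. Then
\begin{equation}\label{Lp2}
\int_0^T\!\!\int|u|^{p+1}\,dx\,dt=O(T^\kappa),\quad T\to\infty.
\end{equation}
There is a free wave $v$, and a set $Z\subset\R_+$ with $|Z\cap[0,T]|=O(T^\kappa\log T)$, so that \eqref{scat} holds as $t\to\infty$ outside of $Z$. If $n=3$ and $\Kob=\emptyset$, then $u\in L^{p+1}(\R_+\times\R^3)$ and we can take $Z=\emptyset$.
\end{theorem}

For both nonlinearities we shall also show that the radiation field exists, with no exceptional times (Proposition \ref{rad}).

The proofs have three parts. In \S 2 we pass to hyperbolic coordinates, as in \cite{Ta}. There Levine's concavity argument \cite{Le} shows that the dilation energy of a global solution is never negative, and this takes the place of coercivity. The pairing of a monotone energy with concavity is modeled on the work of Antonini and Merle \cite{AM} and Merle and Zaag \cite{MZ} in backward light cones, and concavity was used on hyperbolic space by Shen and Staffilani \cite{SS}. In \S 3 we use the $r$-weighted identity of Dafermos and Rodnianski \cite{DR}, which Yang \cite{Y} applied to the defocusing equation with weights $r^\gamma$, $\gamma<m$. We take $\gamma=m$. The nonlinearity is then an exact derivative, and so its sign does not matter. In \S 4 we rule out a loss of compactness in the angular variables. For $|u|^p$ this follows from a monotonicity of the Radon transform, and for $|u|^{p-1}u$ from comparing $u$ with its rotations. The theorems are deduced in \S 5.

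\section{Main estimates}

From now on $u$ is a global solution and, unless we say otherwise, $F$ is either of the two nonlinearities. Constants may depend on $u$. It is convenient to translate in time so that the data are given at $t_0=R+1$. We write
$$r=|x|,\quad \omega=x/r,\quad \tau=t-r,\quad s=(t^2-r^2)^{1/2},\quad L=\partial_t+\partial_r,\quad \Lb=\partial_t-\partial_r,$$
and $\ang=r^{-1}\nabla_\omega$. On the support of $u$ we have $\tau\ge1$, and hence $s\le t\le s^2$. Let $G(z)=zF(z)/(p+1)$, so that $G'=F$, and let
$$P(t)=\int|u(t,x)|^{p+1}\,dx,\qquad E=\int\Bigl(\tfrac12|u'|^2-G(u)\Bigr)dx.$$
Since $E$ is conserved,
\begin{equation}\label{energy}
\|u'(t)\|_2^2\le 2E+P(t).
\end{equation}

We shall compute as if $u$ were smooth. To justify this on a bounded time interval, approximate $(f,g)$ in $H^1_0\times L^2$, and $F(u)$ in $L^1_tL^2_x$, by smooth functions compactly supported in the interior. The corresponding solutions of the linear Dirichlet problem are smooth, and they converge to $u$ in the energy norm. Our integrated identities pass to the limit once the boundary terms, which have a favorable sign, are dropped. One then uses $F(u)u'=(G(u))'$.

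Write $(t,x)=e^\sigma(\cosh\rho,\omega\sinh\rho)$, so that $s=e^\sigma$ and $y=(\rho,\omega)$ ranges over hyperbolic space $\Hn$. Outside of the obstacle, $\phi=s^cu$ satisfies
\begin{equation}\label{hyp}
\partial_\sigma^2\phi-\Delta_{\Hn}\phi-c^2\phi=e^{\kappa\sigma}F(\phi).
\end{equation}
We also have
\begin{equation}\label{vol}
dx\,dt=s^{n+1}dy\,d\sigma,\qquad |u|^{p+1}dx\,dt=e^{\kappa\sigma}|\phi|^{p+1}dy\,d\sigma,
\end{equation}
and likewise for $G$. For $\sigma>\sigma_0=\log t_0$ the hyperboloid $\{s=e^\sigma\}$ lies in $\{t>t_0\}$, and $\phi$ has compact support on it. Put
\begin{gather*}
N(\sigma)=\int\phi^2dy,\quad A(\sigma)=\int(\partial_\sigma\phi)^2dy,\quad B(\sigma)=\int\bigl(|\nabla_y\phi|^2-c^2\phi^2\bigr)dy,
\\
W(\sigma)=e^{\kappa\sigma}\int G(\phi)\,dy,\qquad \En=\tfrac12(A+B)-W.
\end{gather*}
These are locally integrable functions of $\sigma$. Since the spectrum of $-\Delta_{\Hn}$ is $[c^2,\infty)$, we have $B\ge0$.

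\begin{lemma}\label{mono}
On $(\sigma_0,\infty)$ we have $\En'\le-\kappa W$ in the sense of distributions. There is also a constant $I_0$ so that, for almost every $\sigma>\sigma_0$,
\begin{equation}\label{I0}
\En(\sigma)+\kappa\iint_{t\ge t_0,\ s\le e^\sigma}G(u)\,dx\,dt\le I_0.
\end{equation}
If $F(u)=|u|^{p-1}u$, then $I_0\le C(n,R)(\|\nabla f\|_2^2+\|g\|_2^2)$.
\end{lemma}

\begin{proof}
Multiplying \eqref{hyp} by $\partial_\sigma\phi$ gives
\begin{multline*}
\partial_\sigma\Bigl[\tfrac12\bigl((\partial_\sigma\phi)^2+|\nabla_y\phi|^2-c^2\phi^2\bigr)-e^{\kappa\sigma}G(\phi)\Bigr]-\mathrm{div}_y(\partial_\sigma\phi\,\nabla_y\phi)
\\
=-\kappa e^{\kappa\sigma}G(\phi).
\end{multline*}
We integrate this between two hyperboloids, or between $\{t=t_0\}$ and a hyperboloid.

Let $\mathbf n$ be the outer unit normal of the region along $\R\times\partial\Kob$ for the metric $-d\sigma^2+dy^2$. Since $\phi=0$ there, this part of the boundary contributes $\frac12\int\langle\partial_\sigma,\mathbf n\rangle(\mathbf n\phi)^2$ to the increase of $\En$. The metric is conformal to the Minkowski metric and $\partial_\sigma=t\partial_t+x\cdot\nabla_x$. So $\langle\partial_\sigma,\mathbf n\rangle$ is a positive multiple of $-x\cdot\nu$, and as in \cite{Mo} the contribution is nonpositive.

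Finally, $I_0$ is the flux through $\{t=t_0,\ |x|\le R\}$, which is a compact subset of the open cone $\{t>r\}$. Its integrand is a quadratic form in $(u,u')$ with bounded coefficients, minus a positive multiple of $G(u)$. When $G\ge0$, the last assertion follows from Poincar\'e's inequality.
\end{proof}

The next lemma is where global existence gives a quantitative bound.

\begin{lemma}\label{levine}
The function $e^{-\kappa\sigma}\En(\sigma)$ is nonincreasing and nonnegative.
\end{lemma}

\begin{proof}
Since $W\ge-\En$, Lemma \ref{mono} gives $\En'\le\kappa\En$. This is the first assertion, after changing $\En$ on a null set. If $\En(\sigma_*)<0$, it follows that $\En(\sigma)\le\En(\sigma_*)$ for $\sigma\ge\sigma_*$. Multiplying \eqref{hyp} by $\phi$, which produces no boundary terms, we get
$$N''=2A-2B+2(p+1)W=(p+3)A+(p-1)B-2(p+1)\En.$$
So $N''$ is bounded below by a positive constant for $\sigma\ge\sigma_*$, and $N$ and $N'$ are eventually positive. Since $(N')^2\le4NA$, we also have $NN''\ge\frac{p+3}4(N')^2$. Hence on a half-line $N^{-(p-1)/4}$ is positive, concave and strictly decreasing, which is impossible.
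\end{proof}

We can now prove our main estimate. Let
$$\Theta(t,x)=\frac t\tau(Lu)^2+\frac\tau t(\Lb u)^2+|\ang u|^2+\frac{u^2}{\tau t}+|u|^{p+1}.$$

\begin{proposition}\label{main}
For $S\ge t_0$,
\begin{equation}\label{mainest}
\iint_{t\ge t_0,\ s\le S}\Theta\,dx\,dt\le CS^\kappa.
\end{equation}
In particular, $\int_{t_0}^TP(t)\,dt\le CT^\kappa$.
\end{proposition}

\begin{proof}
Fix $\sigma_1>\sigma_0$. The part of the support where $\sigma\le\sigma_1+1$ is bounded, and so it contributes a constant. For $\sigma\ge\sigma_1$ the two lemmas give $0\le\En(\sigma)\le Ce^{\kappa\sigma}$ and $\int_{\sigma_1}^\sigma W\le C$. Therefore
$$\int_{\sigma_1}^\sigma(A+B)=2\int_{\sigma_1}^\sigma(\En+W)\le Ce^{\kappa\sigma}.$$
By the Schwarz inequality on unit intervals, $N(\sigma)^{1/2}\le C+\int_{\sigma_1}^\sigma A^{1/2}\le Ce^{\kappa\sigma/2}$. Thus
\begin{equation}\label{H1}
\int_{\sigma_1}^\sigma\!\int\bigl((\partial_\sigma\phi)^2+|\nabla_y\phi|^2+\phi^2\bigr)\,dy\,d\sigma\le Ce^{\kappa\sigma}.
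\end{equation}
We have $\partial_\sigma+\partial_\rho=(t+r)L$ and $\partial_\sigma-\partial_\rho=\tau\Lb$, and the angular part of $\nabla_yu$ has length $s|\ang u|$. Since $s^2=\tau(t+r)$, it follows from \eqref{vol} and \eqref{H1} that the quadratic terms in $\Theta$ satisfy \eqref{mainest}.

For the last term, let $\tilde\phi=\phi$ if $F$ is odd and $\tilde\phi=|\phi|$ otherwise, so that $\tilde\phi F(\phi)=|\phi|^{p+1}$. Multiply \eqref{hyp} by $\chi\tilde\phi$, where $\chi$ is a cutoff in $\sigma$ with $|\chi'|\le C$ that equals one on $[\sigma_1+1,\log S]$ and vanishes outside of $[\sigma_1,\log S+1]$. After one integration by parts, \eqref{H1} shows that $\iint\chi e^{\kappa\sigma}|\phi|^{p+1}\le CS^\kappa$. The final assertion holds because $s\le t$.
\end{proof}

When the potential energy has a sign, or nearly does, we can say more.

\begin{proposition}\label{finite}
Suppose that $F(u)=|u|^{p-1}u$, or that $n=3$ and $\Kob=\emptyset$. Then $P$ is integrable and $P(t)\to0$ as $t\to\infty$. In the first case \eqref{Lp} holds, and $\sup_t\|u'(t)\|_2$ is bounded in terms of $n$, $p$, $R$ and $\|\nabla f\|_2+\|g\|_2$.
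\end{proposition}

\begin{proof}
If $F$ is odd, \eqref{Lp} follows from \eqref{I0} and $\En\ge0$.

Next let $F(u)=|u|^p$, $n=3$ and $\Kob=\emptyset$, and let $u_0$ be the free wave with the same data as $u$. The forward fundamental solution is nonnegative, and so $u\ge u_0$. Consequently
$$|u|^{p+1}\le(p+1)G(u)+2|u_0|^{p+1},$$
and by \eqref{I0} it suffices to see that $u_0\in L^{p+1}$. The functions $u_0$ and $(x_i\partial_j-x_j\partial_i)u_0$ solve the free equation with compactly supported data in $L^2\times H^{-1}$, and so they are bounded in $L^2(\R^3)$. So is $u_0'$. By Huygens' principle $u_0$ is supported where $1\le\tau\le2R+1$. Hence for large $t$ the function $ru_0$ is bounded in $H^1([1,2R+1]\times S^2)\subset L^{p+1}$. This gives $\|u_0(t)\|_{p+1}^{p+1}\le Ct^{-m}$, which is integrable.

To obtain bounds at fixed times we use an interpolation argument of Merle and Zaag \cite{MZ}. Let $\zeta(z)=\min(|z|^{p+1},|z|^{(p+3)/2})$ and $M(t)=\int\zeta(u)\,dx$. Then $M\le P$. Since $|\zeta'(z)|\le C|z|^{(p+1)/2}$, \eqref{energy} gives $|M'|\le CP^{1/2}(2E+P)^{1/2}$. Therefore
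$$M(t)\le\int_t^{t+1}\bigl(P+|M'|\bigr)\,dt'\longrightarrow0.$$
Put $q=2n/(n-2)$ and define $\lambda\in(0,1)$ by $p+1=(1-\lambda)\frac{p+3}2+\lambda q$. H\"older's inequality on $\{|u|>1\}$ and Sobolev's inequality yield
$$P\le M+CM^{1-\lambda}(2E+P)^{\lambda q/2}.$$
The inequality $\lambda q<2$ is equivalent to $p<1+4/(n-1)$. So $P$ is bounded and tends to zero. If $F$ is odd, then $2E\le\|\nabla f\|_2^2+\|g\|_2^2$, and by \eqref{Lp} all of these bounds depend only on the stated quantities.
\end{proof}

\section{Estimates near the light cone}

Let $\psi=r^cu$ and
$$\Psi(t,\tau,\omega)=\psi(t,(t-\tau)\omega),$$
so that $\partial_t\Psi=L\psi$ and $\partial_\tau\Psi=-\partial_r\psi$. For $\Lambda\ge t_0$, let $\|\cdot\|_\Lambda$ be the norm of $L^2((0,\Lambda)\times\Sn,d\tau\,d\omega)$. We only use it for $t\ge2\Lambda$. Then $r\ge t/2>R$ when $\tau\le\Lambda$, and the obstacle plays no role. By Hardy's inequality, and since $\Psi=0$ for $\tau<1$,
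\begin{equation}\label{hardy}
\Lambda^{-1}\|\Psi(t)\|_\Lambda\le\|\partial_\tau\Psi(t)\|_\Lambda\le C\|u'(t)\|_2,
\end{equation}
with $C$ independent of $\Lambda$.

\begin{proposition}\label{cone}
There is a constant $C$ so that
\begin{equation}\label{tight}
\int_{|x|<t-\Lambda}|u'(t,x)|^2\,dx\le C\bigl(\Lambda^{\kappa-1}+P(t)\bigr),\quad \Lambda\ge t_0,\ \ t\ge4\Lambda.
\end{equation}
Also, for each $\Lambda\ge t_0$,
\begin{gather}
\|\partial_t\Psi(t)\|_\Lambda^2+t^{-2}\|\nabla_\omega\Psi(t)\|_\Lambda^2\le C_\Lambda\bigl(t^{-m}+P(t)\bigr),\quad t\ge8\Lambda,\label{good}
\\
\int_{8\Lambda}^\infty\Bigl(t\|\partial_t\Psi(t)\|_\Lambda^2+t^{-2}\|\nabla_\omega\Psi(t)\|_\Lambda^2\Bigr)\,dt<\infty.\label{goodint}
\end{gather}
\end{proposition}

\begin{proof}
With $\mu=c(c-1)\ge0$, the equation for $\psi$ is
\begin{equation}\label{psi}
L\Lb\psi=r^{-2}(\Delta_\omega\psi-\mu\psi)+r^{-m}F(\psi).
\end{equation}
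Define functions of $(t,r)$ by
\begin{gather*}
X=\int_{\Sn}(L\psi)^2,\qquad Y=\int_{\Sn}(\Lb\psi)^2,\qquad D=\int_{\Sn}\bigl(|\nabla_\omega\psi|^2+\mu\psi^2\bigr),
\\
V=\tfrac12r^{-2}D-r^{-m}\int_{\Sn}G(\psi),\qquad e=\tfrac14(X+Y)+V,\qquad h=\tfrac12X+V.
\end{gather*}
If we multiply \eqref{psi} by $\partial_t\psi$ and by $r^mL\psi$ and integrate over the sphere, we get
\begin{gather*}
\partial_te+\tfrac14\partial_r(Y-X)=0,
\\
\Lb\bigl(\tfrac12r^mX\bigr)+L(r^mV)=-\tfrac m2r^{m-1}X-\tfrac\kappa2r^{m-3}D.
\end{gather*}
Note that the nonlinearity does not appear in the right side. Let $b=(1-\tau/\Lambda)_+$, and for $t\ge2\Lambda$ put
$$U(t)=\int b^2e\,dr,\qquad H(t)=\int bh\,dr,\qquad I(t)=\int br^mh\,dr.$$
The two identities give
\begin{gather}
U'=-\tfrac2\Lambda H,\label{U}
\\
-I'=\frac1\Lambda\int_{\tau<\Lambda}r^mX\,dr+\frac12\int b\bigl(mr^{m-1}X+\kappa r^{m-3}D\bigr)\,dr\ge0.\label{I}
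\end{gather}
Furthermore, $(\partial_r\psi)^2+\mu r^{-2}\psi^2=r^{2c}(\partial_ru)^2+\partial_r(cr^{2c-1}u^2)$, and so
\begin{equation}\label{Uphys}
U(t)=\int b^2\Bigl(\tfrac12|u'|^2-G(u)\Bigr)dx-\frac c\Lambda\int b\,\frac{u^2}r\,dx.
\end{equation}

Let us compare $H$ with $t^{-m}I$. On the support of $b$ we have $0\le1-(r/t)^m\le2\Lambda/t$, and $\int_{\tau<\Lambda}|h|\,dr\le C\int_{\tau<\Lambda}\Theta\,dx$. If $\tau\le\Lambda$ and $t\le T$, then $s^2\le2\Lambda T$. Summing over dyadic $T$ and using \eqref{mainest}, we obtain
\begin{equation}\label{err}
\int_{2\Lambda}^\infty|H-t^{-m}I|\,dt\le C\sum_{T=2^j\Lambda,\ j\ge1}\frac\Lambda T(\Lambda T)^{\kappa/2}\le C\Lambda^\kappa.
\end{equation}

By \eqref{mainest} there is a $t_1\in[2\Lambda,4\Lambda]$ with $\int\Theta(t_1,x)\,dx\le C\Lambda^{\kappa-1}$. Then $I(t_1)\le C\Lambda^{m+\kappa-1}=C\Lambda$. Since $0\le1-b^2\le\min(1,8\tau/t_1)$ at this time, \eqref{Uphys} also shows that $U(t_1)\ge E-C\Lambda^{\kappa-1}$. Now $I$ is nonincreasing and $m>1$. So for $t\ge t_1$, \eqref{err} yields
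$$\int_{t_1}^tH\,dt'\le C\Lambda\cdot\Lambda^{1-m}+C\Lambda^\kappa\le C\Lambda^\kappa.$$
By \eqref{U}, it follows that $U(t)\ge E-C\Lambda^{\kappa-1}$. Using \eqref{Uphys} and the conservation of energy, we conclude that
$$\int(1-b^2)\Bigl(\tfrac12|u'|^2-G(u)\Bigr)dx\le C\Lambda^{\kappa-1},\quad t\ge t_1,$$
which implies \eqref{tight}.

It suffices to prove the other two estimates for the norm $\|\cdot\|_{\Lambda/2}$ and $t\ge4\Lambda$. Here $b\ge1/2$. The inequality $I(t)\le I(t_1)$ gives
$$\int br^m(X+r^{-2}D)\,dr\le2I(t_1)+t^mP(t),$$
which proves \eqref{good}.

To prove \eqref{goodint}, note that by Proposition \ref{main} there are arbitrarily large $t$ with $P(t)\le1$. At these times $U(t)$ is bounded above, by \eqref{Uphys} and \eqref{energy}. Hence, by \eqref{U} and \eqref{err}, $\int_{t_1}^t(t')^{-m}I(t')\,dt'$ is bounded below along these times. Since $I(t_1)-I(t)\ge0$, this means that
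$$\frac1{m-1}\int_{t_1}^\infty t^{1-m}\bigl(-I'(t)\bigr)\,dt=\int_{t_1}^\infty t^{-m}\bigl(I(t_1)-I(t)\bigr)\,dt<\infty.$$
In view of \eqref{I}, this yields \eqref{goodint}.
\end{proof}

\section{The radiation field}

In this section we prove the following.

\begin{proposition}\label{rad}
There is a function $\Psi_\infty(\tau,\omega)$ that vanishes for $\tau<1$, with $\partial_\tau\Psi_\infty\in L^2(\R\times\Sn)$, so that $\|\Psi(t)-\Psi_\infty\|_\Lambda\to0$ as $t\to\infty$ for every $\Lambda$.
\end{proposition}

Fix $\Lambda\ge t_0$. By \eqref{goodint} and Proposition \ref{main}, for large $j$ we can choose $T_j\in[2^j,2^{j+1}]$ so that
\begin{equation}\label{Tj}
P(T_j)+\|\partial_t\Psi(T_j)\|_\Lambda^2+T_j^{-1}\|\nabla_\omega\Psi(T_j)\|_\Lambda^2\longrightarrow0.
\end{equation}
Write $\Psi_j=\Psi(T_j)$. By \eqref{energy} and \eqref{hardy}, $\|\Psi_j\|_\Lambda$ is bounded, and $\limsup\|\partial_\tau\Psi_j\|_\Lambda$ is bounded independently of $\Lambda$. Also, by \eqref{goodint} and the Schwarz inequality,
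$$\sup_{T_j\le t\le4T_j}\|\Psi(t)-\Psi_j\|_\Lambda^2\le\log4\int_{T_j}^\infty t\|\partial_t\Psi\|_\Lambda^2\,dt\longrightarrow0.$$
These intervals cover all large $t$. So Proposition \ref{rad} will follow once we show that $\Psi_j$ converges in the norm $\|\cdot\|_\Lambda$.

To do this we test the equation against plane waves. For $\theta\in C_0^\infty((-\infty,\Lambda))$, let
$$J_\theta(t,\omega)=\int\bigl(\partial_tu\,\theta(t-x\cdot\omega)-u\,\theta'(t-x\cdot\omega)\bigr)\,dx.$$
When $t\ge2\Lambda$ the plane wave vanishes near $\Kob$, and so
\begin{equation}\label{J}
\partial_tJ_\theta(t,\omega)=\int F(u)\,\theta(t-x\cdot\omega)\,dx.
\end{equation}
The next lemma relates $J_\theta$ to $\Psi$ by means of the Abel transform
$$\theta^\sharp(\tau)=-2\int_{\R^{n-1}}\theta'\bigl(\tau+\tfrac12|z|^2\bigr)\,dz.$$

\begin{lemma}\label{abel}
The functions $\theta^\sharp$ are dense in $L^2(0,\Lambda)$. For each $\theta$,
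\begin{equation}\label{JPsi}
\Bigl\|J_\theta(T_j,\cdot)-\int_0^\Lambda\Psi_j(\tau,\cdot)\,\theta^\sharp(\tau)\,d\tau\Bigr\|_{L^2(\Sn)}\longrightarrow0.
\end{equation}
\end{lemma}

\begin{proof}
Up to a nonzero constant, $\theta^\sharp(\tau)=\int_\tau^\infty\theta'(\alpha)(\alpha-\tau)^{c-1}d\alpha$. Suppose that $k\in L^2(0,\Lambda)$ is orthogonal to every $\theta^\sharp$, and extend $k$ by zero. Then its fractional integral $\int_{-\infty}^\alpha(\alpha-\tau)^{c-1}k(\tau)\,d\tau$ is constant on $(-\infty,\Lambda)$, and so it vanishes there. Since fractional integration is injective, $k=0$.

For \eqref{JPsi}, write $x=r\eta$ with $r=t-\tau$ and $\eta\in\Sn$, and let
$$\alpha=t-x\cdot\omega=\tau+\tfrac r2|\eta-\omega|^2.$$
We have $\partial_t\psi=\partial_t\Psi+\partial_\tau\Psi$ and $\partial_\tau\alpha=\eta\cdot\omega$. An integration by parts in $\tau$ gives
$$J_\theta(t,\omega)=\int_0^\Lambda\!\!\int_{\Sn}r^c\Bigl[\Bigl(\partial_t\Psi+\frac cr\Psi\Bigr)\theta(\alpha)-(1+\eta\cdot\omega)\Psi\,\theta'(\alpha)\Bigr]d\eta\,d\tau,$$
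where $\Psi=\Psi(t,\tau,\eta)$. The integrand vanishes unless $|\eta-\omega|\le\varepsilon=(2\Lambda/r)^{1/2}$. Since $c=(n-1)/2$, the kernel $r^c\mathbf 1_{|\eta-\omega|\le\varepsilon}$ has bounded integrals in each variable. By Schur's test and \eqref{Tj}, the terms involving $\theta(\alpha)$ tend to zero in $L^2(d\omega)$ when $t=T_j$.

In the remaining term we replace $\Psi(t,\tau,\eta)$ by $\Psi(t,\tau,\omega)$. By the Poincar\'e inequality
$$\iint_{|\eta-\omega|\le\varepsilon}|k(\eta)-k(\omega)|^2d\eta\,d\omega\le C\varepsilon^{n+1}\|\nabla_\omega k\|_{L^2(\Sn)}^2,$$
the error is $O(t^{-1/2}\|\nabla_\omega\Psi\|_\Lambda)$ in $L^2(d\omega)$. This also tends to zero, by \eqref{Tj}. Finally, rescaling $\eta-\omega$ by $r^{1/2}$ shows that
$$-\int_{\Sn}r^c(1+\eta\cdot\omega)\theta'(\alpha)\,d\eta\longrightarrow\theta^\sharp(\tau)$$
as $t\to\infty$, uniformly for $0\le\tau\le\Lambda$.
\end{proof}

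\begin{proof}[Proof of Proposition \ref{rad} for $F(u)=|u|^p$]
If $\theta\ge0$, then by \eqref{J} the sequence $J_\theta(T_j,\omega)$ is eventually nondecreasing, for all $\omega$ at once. By \eqref{JPsi} it is bounded in $L^2(\Sn)$. Hence it converges in $L^2(\Sn)$, by monotone convergence. Every $\theta$ is a difference of two nonnegative ones. So Lemma \ref{abel} shows that $\int_0^\Lambda\Psi_j(\tau,\cdot)k(\tau)\,d\tau$ converges in $L^2(\Sn)$ for a dense set of $k\in L^2(0,\Lambda)$, and therefore for all $k$.

Now expand $\Psi_j$ in a cosine series on $(0,\Lambda)$. Each coefficient converges in $L^2(\Sn)$. The tails of the series are uniformly small because $\|\partial_\tau\Psi_j\|_\Lambda$ is bounded. Thus $\Psi_j$ converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rad} for $F(u)=|u|^{p-1}u$]
We first show that $\Psi_j$ converges weakly. For $k\in C(\Sn)$, \eqref{J} gives
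$$\frac d{dt}\int_{\Sn}J_\theta\,k\,d\omega=\int F(u)w\,dx,\qquad w(t,x)=\int_{\Sn}\theta(t-x\cdot\omega)k(\omega)\,d\omega.$$
On the support of $u$ we have $|w|\le Ct^{-c}\mathbf 1_{\tau<\Lambda}$, and so the integral of $|w|^{p+1}$ over this set at time $t$ is $O(t^{-m})$. Since $u\in L^{p+1}$ by Proposition \ref{finite}, H\"older's inequality shows that the derivative is integrable. Weak convergence now follows from Lemma \ref{abel}.

It remains to prove that the sequence is precompact. For $0<\varepsilon<1$, let $u_\varepsilon$ be a mollification of $u$ in $t$ at scale $\varepsilon$, and for $O\in SO(n)$ let
$$d(t,x)=u_\varepsilon(t,Ox)-u_\varepsilon(t,x).$$
Fix $T\ge4\Lambda$ and set $\gamma(T)=\int_{T-1}^\infty P\,dt$. The region $\{t\ge T,\ \tau<\Lambda\}$ is invariant under rotations and avoids the obstacle. In this region
$$\|\square d\|_{L^{(p+1)/p}}\le2\gamma(T)^{p/(p+1)},\qquad\|\partial_td\|_{L^{p+1}}\le C\varepsilon^{-1}\gamma(T)^{1/(p+1)}.$$
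So the energy inequality outside of a forward light cone gives
$$\|d'(t)\|_{L^2(\tau<\Lambda)}^2\le\|d'(T)\|_{L^2(\tau<\Lambda)}^2+C\varepsilon^{-1}\gamma(T),\quad t\ge T.$$
The first term on the right tends to zero as $O$ tends to the identity. Since $d=0$ for $\tau\le0$, the left side controls $\|d(t)\|^2_{L^2(\tau<\Lambda)}$. Also, $\|u(t)-u_\varepsilon(t)\|_2\le C\varepsilon$ because $\|u'(t)\|_2$ is bounded. Consequently
$$\limsup_{O\to\mathrm{Id}}\ \sup_{t\ge T}\|\Psi(t,\tau,O\omega)-\Psi(t,\tau,\omega)\|_\Lambda\le C_\Lambda\bigl(\varepsilon+\varepsilon^{-1/2}\gamma(T)^{1/2}\bigr).$$
The right side can be made arbitrarily small by choosing first $\varepsilon$ and then $T$. Hence, for large $j$, $\Psi_j$ is uniformly as close as we please to its average against a fixed smooth bump function on $SO(n)$. These averages are bounded in $H^1((0,\Lambda)\times\Sn)$, and precompactness follows from Rellich's theorem.
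\end{proof}

\section{Scattering}

We require the following theorem of Friedlander \cite{Fr}, in the form given in \cite[Theorem 2.1]{DKM19}. If $n\ge3$ and $\Phi\in L^2(\R\times\Sn)$, there is a unique free wave $v$ so that
\begin{equation}\label{fried}
\bigl\|v'(t)-(1,-\omega)\,r^{-c}\,\Phi(t-r,\omega)\bigr\|_{L^2(\Rn)}\longrightarrow0,\quad t\to\infty.
\end{equation}
We take $\Phi=\partial_\tau\Psi_\infty$.

\begin{proposition}\label{last}
If $t\to\infty$ along any sequence on which $P(t)\to0$, then $\|u'(t)-v'(t)\|_{H^{-\delta}}\to0$ for every $\delta>0$.
\end{proposition}

\begin{proof}
By \eqref{energy}, $u'-v'$ is bounded in $L^2$ along the sequence. So by interpolation it suffices to take $\delta=1$. Let $\chi=\chi_0(\tau/\Lambda)$, where $\chi_0$ is smooth, equals one on $(-\infty,1]$ and vanishes on $[2,\infty)$. By \eqref{tight} and \eqref{fried},
$$\limsup\|(1-\chi)(u'-v')\|_2\le C\Lambda^{(\kappa-1)/2}+C\|\Phi\|_{L^2(\tau>\Lambda)},$$
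and the right side tends to zero as $\Lambda\to\infty$. It therefore suffices to show that $\chi(u'-v')\to0$ in $H^{-1}$ for fixed $\Lambda$.

Let $w=u-r^{-c}\Psi_\infty(t-r,\omega)$. By Proposition \ref{rad}, $w\to0$ in $L^2(\tau<2\Lambda)$. We have
\begin{gather*}
\partial_tu=r^{-c}(\partial_t\Psi+\partial_\tau\Psi),\qquad\partial_ru=-r^{-c}\partial_\tau\Psi-cu/r,
\\
\partial_rw=-r^{-c}(\partial_\tau\Psi-\Phi)-cw/r.
\end{gather*}
By \eqref{good} and \eqref{hardy}, the functions $r^{-c}\partial_t\Psi$, $\ang u$ and $u/r$ tend to zero in $L^2(\tau<2\Lambda)$. Together with \eqref{fried}, this gives
$$\chi(u'-v')=(-1,\omega)\,\chi\,\partial_rw+o(1)\quad\text{in }L^2.$$
On the support of $\chi$ we have $r\ge t-2\Lambda$. So after an integration by parts, the $H^{-1}$ norm of the first term is at most $C_\Lambda\|w\|_{L^2(\tau<2\Lambda)}$, which tends to zero.
\end{proof}

Theorem \ref{thm1} follows from Propositions \ref{finite} and \ref{last}, and so does the last assertion of Theorem \ref{thm2}. The bound \eqref{Lp2} is contained in Proposition \ref{main}. For the rest of Theorem \ref{thm2}, take $Z=\{t:\,P(t)>1/\log(2+t)\}$. Its measure is estimated by \eqref{Lp2} and Chebyshev's inequality, and Proposition \ref{last} applies outside of it. This completes the proofs.

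\section{Some further consequences}

Let $u$ be as in Theorem \ref{thm1}. Since $P(t)\to0$, we have $\|u'(t)\|_2^2\to2E$, and in particular $E\ge0$. The Fourier transform of $v'(t)$ is dominated by a fixed $L^2$ function, and so \eqref{scat} implies that the inner product of $u'-v'$ with $v'$ tends to zero. Hence
$$\lim_{t\to\infty}\|u'(t)-v'(t)\|_2^2=2E-\|v'(0)\|_2^2.$$
By \eqref{tight} no energy stays behind the light cone. The only remaining obstruction to scattering in the energy norm is a transfer of energy to ever higher frequencies near the cone, and our arguments do not exclude this in general.

It cannot occur if $u$ is radial. In that case \eqref{hardy} shows that $\Psi$ is uniformly bounded for $\tau\le\Lambda$, and \eqref{psi} becomes
$$\partial_t(\partial_t\Psi+2\partial_\tau\Psi)=-\mu r^{-2}\Psi+r^{-m}F(\Psi).$$
The right side is integrable in $t$. By \eqref{good}, $\partial_\tau\Psi(t)$ then converges in the norm $\|\cdot\|_\Lambda$, and the proof of Proposition \ref{last} gives \eqref{scat} with $\delta=0$.

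We also remark that Theorem \ref{thm1} applies to solutions that lie on the threshold of blow-up. Take $n=3$, where \eqref{eq} is locally well posed in $H^1_0\times L^2$ for a time that depends only on the norm of the data. Since our bound for $\|u'(t)\|_2$ depends only on this norm and on $R$, the set of data supported in $\{|x|\le R\}$ that lead to global solutions is closed. If $f\ne0$, the data $\lambda(f,g)$ have negative energy for large $\lambda$. So there is a largest $\lambda\ge0$ for which the solution is global. This solution is a limit of solutions that blow up, and yet it satisfies \eqref{scat}.

\end{document}
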